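\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\theoremstyle{remark}
\newtheorem{example}[defin]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{lemm}[defin]{Lemma}
\newtheorem{cor}[defin]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\St}{\mathrm{St}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cok}{\operatorname{cok}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\numberwithin{equation}{section}

\begin{document}

\title{Orbit equivalence of irreducible shifts of finite type is flip conjugacy}
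\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two irreducible shifts of finite type are topologically orbit equivalent if and only if one of them is conjugate to the other or to its inverse. Nothing is assumed about the orbit cocycles. The same conclusion follows from an isomorphism of the crossed product $C^*$-algebras, or of their unital ordered $K_0$-groups. Thus an invariant which for minimal Cantor systems does not even see the entropy determines an irreducible shift of finite type up to the direction of time.
\end{abstract}

\maketitle

\section{Introduction}

A minimal Cantor system can be presented as the Vershik map of an ordered Bratteli diagram \cite{HPS}, and this presentation separates two kinds of information. The diagram alone gives the ordered $K_0$-group, which determines the orbit structure and the crossed product \cite{GPS}. The order gives the rest, and that is most of the dynamics. For instance, systems of every entropy are strongly orbit equivalent to the dyadic odometer \cite{BH94}.

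Downarowicz and Karpel \cite{DK} showed that Bratteli-Vershik models which determine the system exist far beyond the minimal case, in particular for all irreducible shifts of finite type (SFTs), and they described such a model for the full shift. This leads to the question of how the information is divided for these systems. How much does the orbit structure of an SFT remember?

\begin{defin}
Two systems are \emph{orbit equivalent} if some homeomorphism between their spaces maps orbits onto orbits. They are \emph{flip conjugate} if one is conjugate to the other or to its inverse.
\end{defin}

For transitive systems, an orbit equivalence with a continuous cocycle forces flip conjugacy, by a theorem of Boyle (see \cite{BT}). The minimal systems show that continuity cannot be dropped in general. The closest earlier work on SFTs is that of Boyle and Handelman \cite{BH96}. They proved that the ordered $K_0$-group of an irreducible SFT determines its flow equivalence class. So orbit equivalent irreducible SFTs are flow equivalent, and they obviously have the same zeta function. The classification up to orbit equivalence, and in particular the question whether it is just flip conjugacy, was left open (see also \cite{Bo08}).

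One difficulty is that conjugacy of SFTs is itself hard to recognize. Kim and Roush \cite{KR} showed that shift equivalence does not imply it, even for mixing SFTs (see the survey \cite{BS}, and \cite{Je} for recent computations). So it would not be enough to show that orbit equivalence preserves the dimension group. A conjugacy has to be constructed.

We show that the answer is positive, under hypotheses weaker than orbit equivalence (Theorem \ref{main}). The proof has two parts. In Section \ref{labels} we label the edges of one SFT by independent variables and transport the labels to the other. A theorem of Bruns on the generic determinant then gives an algebraic equivalence between the two presentations which is trivial in low degrees. In Sections \ref{signed}--\ref{proof} we show that such an equivalence yields a conjugacy.

Several ingredients come from earlier work. The row and column moves on polynomial matrices are due to Kim, Roush and Wagoner \cite{KRW} and to Boyle and Wagoner \cite{BW}. Splitting off loops one at a time is used by Boyle, Buzzi and G\'omez \cite{BBG}. Deforming an equivalence by small steps is the idea of the path method over $\R$ \cite{BKR}. The role of $K_2$ of truncated polynomial rings as an obstruction was found by Wagoner \cite{Wa}. Our use of centrality is modelled on the congruence subgroup problem \cite{BMS} and on \cite[\S7]{Mi}.

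\section{Preliminaries}

All shifts are two-sided. We use basic facts on SFTs and the Perron-Frobenius theory freely (see \cite{LM}).

Let $K^0(X)$ be the group $C(X,\Z)/\{f-f\circ\sigma\}$, ordered by the classes of nonnegative functions, with order unit $[1]$. It is the unital ordered $K_0$-group of the crossed product $C(X)\rtimes\Z$ \cite{BH96}. For a periodic orbit $\gamma$ we write $\gamma(f)=\sum_{x\in\gamma}f(x)$.

\begin{defin}
A \emph{matching} of $X$ and $Y$ is a length-preserving bijection $\gamma\mapsto\gamma'$ between their periodic orbits with the following property. For every $f\in C(X,\Z_+)$ there is $f'\in C(Y,\Z_+)$ with $\gamma'(f')=\gamma(f)$ for all $\gamma$, and vice versa.
\end{defin}

\begin{lemm}\label{match}
A homeomorphism which induces a bijection of periodic orbits gives a matching. So does a unital order isomorphism $K^0(X)\to K^0(Y)$.
\end{lemm}

\begin{proof}
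The first claim is clear. Positive homomorphisms $K^0(X)\to\Z$ are invariant measures with integer values on clopen sets, i.e., finite sums of periodic orbits. The periodic orbits are the indecomposable ones, so an order isomorphism matches them. It preserves lengths because it is unital.
\end{proof}

Inequalities between polynomials, series and matrices are meant coefficientwise. We write $e_i$ for the standard column vectors and $e_{ij}$ for the matrix units, and we put $E_{ij}(y)=I+ye_{ij}$ for $i\ne j$.

\begin{defin}
A \emph{graph matrix} is a square matrix $G$ over $\Z_+[t]$ with $G(0)$ nilpotent. Each monomial $t^k$ of $G_{ij}$, counted with multiplicity, is an \emph{edge} of length $k$ from $i$ to $j$. The system $X_G$ consists of the bi-infinite paths with integer times assigned to their vertices, so that an edge of length $k$ takes time $k$. The shift lowers all times by one.
\end{defin}

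This is an SFT, and for $G=tA$ it is the edge shift of $A$. Let $z=t^ke_{ij}$ be an edge of $G$ with $i\neq j$. The \emph{left move} on $z$ replaces $I-G$ by $(I+z)(I-G)$, that is, $G$ by $G-z+zG$. It merges $z$ with each edge that may follow it. The \emph{right move} replaces $I-G$ by $(I-G)(I+z)$ and merges $z$ with each edge that may precede it. Both moves give conjugacies. They also apply to graphs with labelled edges, the label of a merged edge being the product of the labels. A vertex without incoming edges, or without outgoing edges, can be made isolated by such moves. Isolated vertices may be added or deleted at will.

\begin{lemm}\label{greedy}
Let $G,G'$ be matrices and $y$ a row over $t\Z_+[[t]]$, with $y_i=0$ and $I-G'=(I+e_iy)(I-G)$. Then the monomials of $y$, taken in order of degree, give a sequence of left moves starting from $G$. Those of degree less than $k$ can be made on any nonnegative matrix congruent to $G$ modulo $t^k$. The same holds for columns and right moves.
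\end{lemm}

\begin{proof}
Row $i$ of $G'$ is obtained from row $i$ of $G$ by adding $yG-y$, and $yG$ has higher order than $y$. So a monomial of least degree in $y$ is an edge of $G$. Make this move, and repeat with the rest of $y$.
\end{proof}

Now let $R$ be a commutative ring, $J$ an ideal and $n\ge5$. Let $E_n(J)$ be the group generated by the $E_{ij}(y)$ with $y\in J$, and let $E_n(R,J)$ be its normal closure in $E_n(R)$. The latter is the image of the kernel of the map of Steinberg groups $\St_n(R)\to\St_n(R/J)$. We regard words in elementary matrices also as elements of $\St_n(R)$, and write $K_2(n,R)$ for the kernel of $\St_n(R)\to E_n(R)$. If $d=1-xy$ is a unit, put
\[
W_{ij}(x,y)=E_{ij}(x/d)\,E_{ji}(y)\,E_{ij}(-x)\,E_{ji}(-y/d).
\]
This matrix is diagonal, with $d^{-1}$ at $i$ and $d$ at $j$. So whenever $m\ge3$ and $1-t^m$ is a unit, the word
\[
c_m=W_{ij}(t^2,t^{m-2})^{-1}\,W_{ij}(t,t^{m-1})
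\]
lies in $K_2(n,R)$. We need the following known facts.

\begin{enumerate}[(E1)]
\item The group $E_n(R,J)$ is generated by the matrices $E_{ji}(c)E_{ij}(y)E_{ji}(-c)$ with $c\in R$, $y\in J$. Moreover $E_n(R,J^2)\subset E_n(J)$ \cite{Va86}.
\item If $g\in\mathrm{GL}_n(R)$ and $g\equiv I$ modulo $J$, then $[g,E_n(R)]\subset E_n(R,J)$ \cite{Va81}.
\item The group $K_2(n,\R)$ is generated by Steinberg symbols, which are words in $E_{12}$ and $E_{21}$ \cite[\S9]{Mi}. Also $\St_n(R\times R')=\St_n(R)\times\St_n(R')$.
\item For $2\le N<N'$, the kernel of $K_2(n,\Z[t]/t^{N'})\to K_2(n,\Z[t]/t^N)$ is generated by the $c_m$ with $N<m\le N'$. Each $c_m$ may be written with any pair of indices.
\end{enumerate}

Let us recall why (E4) holds. By injective stability \cite{vdK} we may work in the stable $K_2$. In terms of Dennis-Stein symbols \cite[III.5.11]{We} we have $W_{ij}(x,y)=\langle-y,-x\rangle h_{ji}(d)$, and the relation $\langle a,bc\rangle=\langle ab,c\rangle\langle ca,b\rangle$ gives $c_m=\langle t^{m-1},t\rangle^{-1}$. The kernel of $K_2(\Z[t]/t^m)\to K_2(\Z[t]/t^{m-1})$ is generated by the symbols with an entry in $(t^{m-1})$ \cite[III.5.11.1]{We}. By the Dennis-Stein relations these are powers of symbols $\langle t^{m-1},a\rangle$, which are additive in $a$ and trivial for $a=1$ and for $a=t^j$, $j\ge2$. So this kernel is generated by $c_m$, and (E4) follows by induction.

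\section{Formulation of the main result}

\begin{thm}\label{main}
For irreducible shifts of finite type $X$ and $Y$ the following are equivalent.
\begin{enumerate}[(i)]
\item $X$ and $Y$ are flip conjugate.
\item $X$ and $Y$ are orbit equivalent.
\item Some homeomorphism $X\to Y$ induces a bijection of periodic orbits.
\item The $C^*$-algebras $C(X)\rtimes\Z$ and $C(Y)\rtimes\Z$ are isomorphic.
\item $K^0(X)$ and $K^0(Y)$ are isomorphic as unital ordered groups.
\end{enumerate}
\end{thm}

We do not claim that a given orbit equivalence or isomorphism is itself induced by a flip conjugacy. The conjugacy will come from the following criterion.

Suppose that $X_G$ is mixing with entropy $\log\lambda>0$. Then $I-G(1/\lambda)$ has a nonnegative left null vector $\ell_G$, unique up to scale. We call an equivalence $U(I-G)V=I-G'$ \emph{positive} if $\ell_{G'}U(1/\lambda)$ is a positive multiple of $\ell_G$. Left and right moves are positive, and so are inverses and compositions of positive equivalences.

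\begin{thm}\label{crit}
Let $N\ge2$, and let $G_1,G_2$ be $n\times n$ graph matrices presenting mixing SFTs of positive entropy. Assume that
\begin{enumerate}[(a)]
\item modulo $t^{2N}$, both are congruent to $\diag(t^{m_1},\dots,t^{m_r},0,\dots,0)$, where $r\ge2$ and $1\le m_i<2N$,
\item $X_{G_1}$ has a periodic orbit of every length $m>N$,
\item there is a positive equivalence $U(I-G_1)V=I-G_2$ with $U,V\in E_n(\Z[t],(t^N))$.
\end{enumerate}
Then $X_{G_1}$ and $X_{G_2}$ are conjugate.
\end{thm}

Both theorems are proved in Section \ref{proof}, after three preparatory sections.

\section{Generic labels}\label{labels}

\begin{lemm}\label{pres}
Let $X$ be the edge shift of a primitive graph, with at least two periodic orbits of length less than $2N$. Then $X$ is presented by a graph matrix whose edges stand for paths of the given graph, and such that:
\begin{enumerate}[(1)]
\item the orbits of length less than $2N$ are given by loops at distinct vertices, and all other edges have length at least $2N$,
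\item every entry contains at least two edges.
\end{enumerate}
\end{lemm}

\begin{proof}
Pass to a higher block graph in which the short orbits are disjoint simple cycles. Repeat left moves on a shortest edge which is not a loop, until all such edges have length at least $2N$. Then (1) holds. Delete the vertices lying on no cycle. Then eliminate the vertices without loops one by one, using left moves on their incoming edges.

Now the graph is irreducible and has at least two vertices, each with a loop. A left move on an edge $i\to j$ therefore leaves an edge $i\to j$, and it adds an edge $i\to l$ for every edge $j\to l$ with $l\ne j$. So further moves make all entries nonzero, then give each vertex two loops, and finally give (2).
\end{proof}

\begin{prop}\label{generic}
Let $X$ and $Y$ be matched mixing SFTs of positive entropy. Then, after possibly replacing $X$ by its inverse, they have presentations satisfying the hypotheses of Theorem \ref{crit}.
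\end{prop}

\begin{proof}
\emph{Step 1: the labels.} Apply Lemma \ref{pres} to $Y$. By (2), we can give the edges nonzero complex weights for which the weighted adjacency matrix is the identity, of size at least two. Subdividing the edges, we get an edge shift presentation $B^0$ of $Y$ with weights $\chi$ such that $I-B^0(\chi)$ has corank at least two. This persists in the higher block graphs, if a block is given the weight of its first edge, because $I-PQ$ and $I-QP$ have the same corank.

The matching turns the indicator of each edge of $B^0$ into a function on $X$. Present $X$ as an edge shift in which these functions depend on the zero coordinate only. Fix $N\geq2$ so large that $X$ has at least two periodic orbits shorter than $2N$ and has orbits of all lengths greater than $N$. Let $A$ be given by Lemma \ref{pres}. Since the edges of $A$ stand for paths, they can be given nonzero complex weights $s^\chi$ such that the weight of every orbit $\gamma$ equals the $\chi$-weight of $\gamma'$.

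Label each edge $e$ of $A$ by its own variable $s_e$, and put $S=\Z[s]$. Let $s_1,\dots,s_r$ be the labels of the short loops. The other variables are called \emph{long}, and they generate an ideal $\mathfrak l$. The matching gives functions $f_e\in C(Y,\Z_+)$ such that $\gamma'(f_e)$ is the number of passages of $\gamma$ through $e$. Choose a higher block graph $B$ of $B^0$ in which the $f_e$ are functions of the edges, and label an edge $y$ by $\prod_es_e^{f_e(y)}$. Then $\gamma$ and $\gamma'$ always have the same label. Write $M_A=I-A(s)$ and $M_B=I-B(s)$. The product formula for the zeta function gives
\[
\det M_A=\prod_\gamma\bigl(1-\operatorname{label}(\gamma)\bigr)=\det M_B=:\Delta .
\]

The matrices $B(s^\chi)$ and $B(\chi)$ give the same weight to every closed path. Hence they are conjugate by a diagonal matrix, and
\begin{equation}\label{corank}
M_B\text{ has corank at least two at the point }s^\chi .
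\end{equation}
Similarly, the substitution $s_e=t^{|e|}$, where $|e|$ is the length of $e$, gives the edges of $B$ new lengths without changing the length of any closed path. The new lengths differ from the old ones by the coboundary of a function of the vertices. So the resulting graph matrix still presents $Y$.

\emph{Step 2: the modules.} Each entry of $M_A$ involves some variables, linearly, and different entries involve different variables. So these entries are part of a system of polynomial generators of $S$. Thus $T=S/(\Delta)$ is the coordinate ring of a generic singular square matrix over a polynomial ring over $\Z$. We use a theorem of Bruns \cite[\S\S8--9]{BV}: the ring $T$ is a normal domain, and every reflexive $T$-module of rank one is isomorphic to $\mathfrak p^k$ or $\mathfrak q^k$ for some $k\ge0$. Here $\mathfrak p$ is generated by a row, and $\mathfrak q$ by a column, of the adjugate of $M_A$.

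Let $M$ be any square matrix over $S$ with determinant $\Delta$. Then $\cok M$ has projective dimension one over $S$ and length one at the prime $(\Delta)$. So it is a maximal Cohen-Macaulay $T$-module of rank one, and hence reflexive. In particular, a row of the adjugate identifies $\cok M_A$ with $\mathfrak p$, and likewise $\cok M_A^{\mathsf T}\cong\mathfrak q$.

Thus $\cok M_B$ is isomorphic to $\mathfrak p^k$ or $\mathfrak q^k$. Its fibre at a complex point has dimension equal to the corank of $M_B$ there, so $k\ne0$ by \eqref{corank}. Now take a point where $M_A=\diag(0,0,1,\dots,1)$. There $\Delta$ vanishes to order exactly two, so the corank of $M_B$ is at most two. Near this point $T$ is defined by an equation $ad=bc$, and each of $\mathfrak p,\mathfrak q$ is isomorphic to an ideal of the form $(a,b)$ or $(a,c)$. So their $k$th powers have fibres of dimension $k+1$, and therefore $k=1$.

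The transpose of $A$ presents the inverse of $X$. So we may assume that $\cok M_A\cong\cok M_B$.

\emph{Step 3: the short orbits.} Let $B_0$ be the subgraph of $B$ formed by the edges whose labels contain no long variable. Suppose a vertex has no loop in $B_0$. In $B$, make left moves on the edges of $B_0$ entering it, and then right moves on those leaving it. The vertex becomes isolated in $B_0$. Repeat this while possible. These moves change neither the module nor the SFT.

The graph $B_0$ has exactly $r$ periodic orbits, labelled $s_1,\dots,s_r$. So we are left with $r$ vertices carrying these loops, and possibly with edges of $B_0$ between them. At the point where all $s_i=1$ and the long variables vanish, $M_A$ has corank $r$. Hence so has $M_B$, which rules out such edges. After adding isolated vertices and renumbering, we have
\[
M_A\equiv M_B\equiv\diag(1-s_1,\dots,1-s_r,1,\dots,1)\pmod{\mathfrak l}.
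\]

\emph{Step 4: the signs.} Let a matrix $\alpha$ over $S$ induce an isomorphism $\cok M_A\to\cok M_B$. Modulo $\mathfrak l$ it induces an automorphism of $\bigoplus_i\Z[s_1,\dots,s_r]/(1-s_i)$. There are no nonzero homomorphisms between different summands, so it acts on the $i$th summand by a unit $\epsilon_i=\pm1$.

Consider the positive real points $s$ at which $A(s)$ has spectral radius one. They form a connected set, since $A(s)$ is linear in $s$. Its closure contains the points $s^{(i)}$ at which $s_i=1$ and all other variables vanish. Let $\mathcal P$ be this set together with the points $s^{(i)}$.

On $\mathcal P$ the matrix $M_A$ has corank one, and hence so has $M_B$. Moreover $B(0)$ is nilpotent and $\Delta(\tau s)\neq0$ for $0\le\tau<1$, so $B(s)$ also has spectral radius one. Therefore $M_A$ and $M_B$ have nonnegative normalized left null vectors $\ell_A,\ell_B$, which are continuous on $\mathcal P$. We have $\ell_B\alpha=c\,\ell_A$ with $c$ continuous and nowhere zero. Changing the sign of $\alpha$ if necessary, we get $c>0$ on $\mathcal P$. Then $\epsilon_i=c(s^{(i)})=1$ for all $i$.

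\emph{Step 5: the equivalence.} The isomorphism is now the identity modulo $\mathfrak l$. So we can represent it and its inverse by matrices $\alpha,\alpha'$ congruent to $I$ modulo $\mathfrak l$. Put
\[
U=\begin{pmatrix}I&0\\I&I\end{pmatrix}\begin{pmatrix}\alpha&I-\alpha\alpha'\\-I&\alpha'\end{pmatrix}.
\]
The second factor has determinant one and inverse $\mat{\alpha'}{\alpha'\alpha-I}{I}{\alpha}$. Hence $U$ maps the image of $M_A\oplus I$ onto the image of $M_B\oplus I$. So $U(M_A\oplus I)V=M_B\oplus I$ for some $V$ over $S$ of determinant one. We have $U\equiv I$ modulo $\mathfrak l$, and therefore also $V\equiv I$.

Since $SK_1(S)=0$ \cite[III.3]{We}, after stabilization $U$ and $V$ are products of elementary matrices. Setting the long variables to zero in these products gives $I$. It follows that $U,V\in E_n(S,\mathfrak l)$. Finally substitute $s_e=t^{|e|}$, which sends $\mathfrak l$ into $(t^{2N})$. The equivalence is positive, because the point $s_e=\lambda^{-|e|}$ lies in $\mathcal P$. Thus (a), (b) and (c) hold.
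\end{proof}

\section{Matrices with negative coefficients}\label{signed}

The intermediate steps of an algebraic equivalence need not be graph matrices. In this section we attach SFTs to matrices which are close to nonnegative ones.

Let $M$ be a matrix over $\Z[t]$ with $M(0)=I$, and let $P$ be a matrix over $t\Z_+[t]$. We call $P$ \emph{admissible} for $M$ if $(I-P)^{-1}(I-P-M)\ge0$. A \emph{realization} of $M$ is a graph matrix
\[
[P,Q,C]=\begin{pmatrix}P&C\\I&Q\end{pmatrix},\qquad M=(I-P)(I-Q)-C,
\]
with $Q,C$ over $t\Z_+[t]$.

\begin{lemm}\label{real}
A realization with given $P$ exists if and only if $P$ is admissible. All such realizations present the same conjugacy class, denoted $X(M,P)$. Moreover, the following hold.
\begin{enumerate}[(a)]
\item If $Z$ is over $t\Z_+[t]$ and $P$ is admissible for $M+Z$, then $X(M,P)=X(M,P+Z)$. In particular, $X(I-G,P)=X_G$ if $G\ge P$.
\item Let $z$ be an edge of $P$ which is not a loop, $E=I+z$ and $I-P'=E(I-P)$. If $P$ is admissible for $M$, then $X(M,P)=X(EM,P')$.
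\item With $z,E$ as in (b), let $I-P'=(I-P)E$. If $(I-P')^{-1}(I-P-M)\ge0$, then $X(M,P)=X(ME,P')$.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $F=(I-P)^{-1}(I-P-M)$. A realization gives $F=Q+(I-P)^{-1}C\ge0$. Conversely, let $F\ge0$, let $k$ be large, and let $Q$ be the part of $F$ of degree less than $k$. Then $C=(I-P)(F-Q)$ vanishes in degrees less than $k$ and agrees with $PQ$ in the other degrees. This gives a realization.

In an arbitrary realization, the right move on an edge $z$ of the block $C$ replaces $(Q,C)$ by $(Q+z,C-z+Pz)$. Repeating this until $C$ has no edges shorter than $k$, we reach the realization just described. This proves uniqueness.

(a) If $[P,Q,C]$ realizes $M+Z$, then $[P,Q,C+Z]$ realizes $M$. Left moves on the edges of $Z$ turn it into $[P+Z,Q,C+ZQ]$. For the last claim take $Z=G-P$ and $Q=C=0$.

(b) The left move on $z$ turns $[P,Q,C]$ into $[P',Q,EC]$.

(c) By the first part we can write $I-P-M=(I-P')Q+C$ with $Q,C\geq0$. Then $[P,EQ,C]$ realizes $M$, and $[P',QE,CE]$ realizes $ME$. The right move on $z$ turns the former into $\mat{P'}{C}{E}{EQ}$. Now consider $[P',Q+z,C]$ and the edge $z$ in its lower right block. The left move on this edge also gives $\mat{P'}{C}{E}{EQ}$, while the right move gives $[P',QE,CE]$.
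\end{proof}

From now on we keep the data of Theorem \ref{crit}. The polynomial $\delta=\det(I-G_1)=\det(I-G_2)$ has a simple zero at $1/\lambda$. We fix $\rho\in(1/\lambda,1)$ such that $\delta$ has no other zero in the disc $|t|\le\rho$. A further bound on $\rho$ will be imposed in Section \ref{states}, where the size $n\ge5$ will also be enlarged. Let
\[
\cA=\Bigl\{a=\sum_{k\geq0} a_kt^k:\ a_k\in\Z,\ \|a\|=\sum|a_k|\rho^k<\infty\Bigr\},
\]
and let $\cA_+$ consist of its nonnegative elements. Matrices are given the row sum norm. Note that an element of small norm is divisible by a high power of $t$. It is therefore a product of two elements of small norm, one of which is a power of $t$.

Let $\cR$ be the ring of sequences in $\Z[t]$ which converge in $\cA$, and let $\bar x$ denote the limit of $x$. The ideal $\cN$ of null sequences satisfies $\cR/\cN=\cA$ and, by the last remark, $\cN^2=\cN$. We put $J_k=\{x\in\cR:\bar x\in t^k\cA\}$ and
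\[
\Gamma=E_n(\cR,J_N).
\]

Call a nonnegative matrix $A$ with $A(0)=0$ \emph{primitive} if every entry of $(I-A)^{-1}$ has eventually positive coefficients.

\begin{defin}
A \emph{point} is a primitive matrix $A$ over $t\cA_+$ with $\det(I-A)=\delta$ and with infinitely many monomials in each column. A \emph{base} of $A$ is a primitive polynomial matrix $P\le A$ such that $P(\rho)$ has spectral radius greater than one. An \emph{approximant} of a matrix over $\cA$ is a matrix $\bM=(M_k)$ over $\cR$ converging to it.
\end{defin}

The matrix $A(1/\lambda)$ has the eigenvalue one and $\rho>1/\lambda$. So all long truncations of a point $A$ are bases. The following estimate is the reason for our choice of $\rho$.

\begin{lemm}\label{open}
Let $P$ be a base of some point, and let $C_0$ be a matrix over $t\cA_+$ with no zero column. Then $(I-P)^{-1}C\ge0$ for all $C$ sufficiently close to $C_0$.
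\end{lemm}

\begin{proof}
The coefficients of $t^k$ in the entries of $(I-P)^{-1}$ are asymptotic to positive multiples of $\mu^k$, for some $\mu>1/\rho$. So those of $(I-P)^{-1}C_0$ are at least $c\mu^k$ for $k\ge k_0$. Those of $(I-P)^{-1}(C-C_0)$ are $O(\|C-C_0\|\mu^k)$, and they vanish for $k<k_0$ if $C$ is close to $C_0$.
\end{proof}

Let $A$ be a point with base $P$. Since $A-P$ has no zero column, $P$ is admissible for every polynomial matrix near $I-A$. For an approximant $\bM$ of $I-A$ we define its \emph{type} $[\bM]$ as the sequence of conjugacy classes $X(M_k,P)$. Two such sequences are identified if they eventually agree. The type does not depend on $P$. Indeed, Lemmas \ref{real}(a) and \ref{open} compare any two bases with a truncation of $A$ containing both. If all $I-M_k$ are graph matrices, then the type is the sequence of their SFTs.

\begin{lemm}\label{small}
For a point $A$ with base $P$ there is $\varepsilon>0$ such that
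\[
X(E_{ij}(y)M,P)=X(M,P)=X(ME_{ij}(y),P)
\]
for all polynomial $M,y$ with $\|M-(I-A)\|<\varepsilon$ and $\|y\|<\varepsilon$. Consequently, multiplication by $E_n(\cR,\cN)$ on either side preserves types.
\end{lemm}

\begin{proof}
Splitting $y$ into monomials, we reduce to $E=I+z$ with $z=t^ke_{ij}$ small. By Lemma \ref{real}(a), (b) and again (a),
\[
X(M,P)=X(M,P+z)=X(EM,P+zP)=X(EM,P).
\]
All admissibility conditions hold by Lemma \ref{open}. On the right we use (c) instead of (b), with the matrices $P+z$ and $P'=P+Pz$. Its hypothesis follows from Lemma \ref{open} and the formula $(I-P')^{-1}=\sum_l((I-P)^{-1}Pz)^l(I-P)^{-1}$.

By (E1), every element of $E_n(\cR,\cN)=E_n(\cR,\cN^2)$ is a finite product of elementary matrices with parameters in $\cN$. This gives the last claim.
\end{proof}

To apply a word over $\cA$ to an approximant, we lift its parameters to $\cR$. By Lemma \ref{small}, the choice of the lifts does not affect types.

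\begin{lemm}\label{large}
Let $A,A'$ be points with $I-A'=E(I-A)$, where $E=I+e_iy$ and $y$ is a row over $t\cA_+$ with $y_i=0$. Then $[E\bM]=[\bM]$ for every approximant $\bM$ of $I-A$. The same holds for columns and multiplication on the right.
\end{lemm}

\begin{proof}
Make the moves of Lemma \ref{greedy} one by one. Each intermediate matrix $A''$ is a point. Indeed, $(I-A'')^{-1}\ge(I-A')^{-1}$, and only finitely many monomials of $A$ have been removed.

Consider one such move, on an edge $z$. Let $P$ be a long truncation of the current point. The move on $z$ turns $P$ into a base $P'$ of the next point. So the type is preserved by Lemma \ref{real}(b), or, for a right move, by Lemmas \ref{real}(c) and \ref{open}.

Now fix a truncation of $A'$ which is a base. After finitely many moves it is also a base of $A''$, the point $A''$ is close to $A'$, and the remaining part of $y$ is small. Lemma \ref{small} finishes the proof.
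\end{proof}

\section{A common diagonal form}\label{states}

For nonnegative series we write $f\succ h$, and say that $f$ \emph{dominates} $h$, if for every $p\ge1$ we have $f\ge t^K(1-t)^{-p}h$ for all large $K$. The following properties are elementary.
\begin{itemize}
\item The series dominated by $f$ are closed under sums, under multiplication by $t^{\pm1}$ and $(1-t)^{-1}$, and under passing to smaller series.
\item The relation persists if $f$ is halved or changed in finitely many coefficients.
\item If $f\succ h$ and $g\ge0$, then $fg\succ hg$.
\item If $\beta>1$, $f_k\ge c\beta^k>0$ for large $k$, and $h_k=O(\beta^k)$, then $f\succ h$.
\end{itemize}
We write $w=t^K/(1-t)$, where $K$ is always taken sufficiently large, and $\one$ for a column of ones. Indices now run from $0$ to $n-1$.

\begin{defin}
A \emph{state} $(f,G)$ consists of a series $f\in t\cA_+$, called the \emph{core}, and a matrix $G$ over $t\cA_+$ indexed by $1,\dots,n-1$. We require that $H=(I-G)^{-1}$ has entries in $\cA$, that they are all dominated by $f$, and that $D=\diag(1-f,I-G)$ has determinant $\delta$. An index is \emph{free} if its row and column in $G$ vanish.

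A \emph{coupling} of the state is a column $u$ and a row $v$ over $t^N\cA_+$ such that:
\begin{itemize}
\item $f\ge vHu$, and $f$ dominates the entries of $Hu$,
\item no entry of $u$ vanishes,
\item all entries of $v$, and at least one entry of $u$, have eventually positive coefficients.
\end{itemize}
\end{defin}

For example, $(w\one,w\one^{\mathsf T})$ is a coupling. Each coupling gives a point
\[
A=\begin{pmatrix}f-vHu&v\\u&G\end{pmatrix},\qquad I-A=\Phi D\Psi,\quad \Phi=I-e_0vH,\quad\Psi=I-Hue_0^{\mathsf T}.
\]
For an approximant $\bM$ of $D$ we define $[\bM]=[\Phi\bM\Psi]$. This does not depend on the coupling. Indeed, by Lemma \ref{large} the type is unchanged when $u$ or $v$ is decreased through couplings, and we have the chain of couplings
\[
(u,v)\ \ge\ (u,w\one^{\mathsf T})\ \le\ (u+w\one,w\one^{\mathsf T})\ \ge\ (w\one,w\one^{\mathsf T}).
\]

Positivity of equivalences is defined for points and states as for graph matrices. For a state, the left null vector is $e_0^{\mathsf T}$. Two states, with matrices $D$ and $D'$, are \emph{linked} if there are $U,V\in\Gamma$ such that $\bar UD\bar V=D'$ is a positive equivalence and $[U\bM V]=[\bM]$ for all approximants $\bM$ of $D$. This is an equivalence relation.

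\begin{lemm}\label{link}
Let $(f,G)$ be a state.
\begin{enumerate}[(a)]
\item Let $E=E_{ij}(y)$ with $i,j\ne0$ and $y\in t\cA_+$. Suppose that $I-G'$ equals $E(I-G)$ or $(I-G)E$, with $G'\ge0$. Then $(f,G')$ is a state, and this multiplication by $E$ preserves types. If $y\in t^N\cA$, the two states are linked.
\item Let $G$ be diagonal, $j$ free, and $G_{ii}=a+b$ with $a\in t^{2N}\cA_+$ and $b\ge0$. Then $(f,G)$ is linked to the state which has $b$ and $a/(1-b)$ in the positions $i$ and $j$.
\item Let $j$ be free and $f=a+b$, where $0\neq a\in t^{2N}\cA_+$, $b\ge0$ and $1-a$ is a unit of $\cA$. Suppose that $b$ dominates $a$ and the entries of $H$. Then $(f,G)$ is linked to the state $(b/(1-a),\,G+ae_{jj})$.
\end{enumerate}
\end{lemm}

\begin{proof}
(a) We have $H'\le H$, so $(f,G')$ is a state. If $(u,v)$ is a coupling of $(f,G)$, then $(Eu,v)$, respectively $(u,vE)$, is a coupling of $(f,G')$. In the first case $\Phi'E=E\Phi$ and $\Psi'=\Psi$. In the second $\Phi'=\Phi$ and $E\Psi'=\Psi E$. Now apply Lemma \ref{large}.

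Note that left multiplications as in (a), with the parameters $G_{ij}/(1-G_{jj})$, \emph{clear} column $j$ of its off-diagonal entries. Columns cleared earlier stay clear.

(b) Replace the block of $G$ with indices $i,j$ by $\mat{b}{t^N}{a/t^N}{0}$. The corresponding block of $H$ becomes $(1-a-b)^{-1}\mat{1}{t^N}{a/t^N}{1-b}$, whose entries are dominated by $f$. So we have a state. Clearing column $j$ and then column $i$ gives $\diag(a+b,0)$. The opposite order gives $\diag(b,a/(1-b))$.

(c) Take $u=w(\one-e_j)+t^{-N}ae_j$ and $v=w\one^{\mathsf T}+t^Ne_j^{\mathsf T}$. Then
\[
f-vHu=b-w^2\one^{\mathsf T}H(\one-e_j)-t^{-N}wa\ge0,
\]
so this is a coupling. In the corresponding point make the right move on the edge $t^N$ from $0$ to $j$. This leaves $u$ unchanged, and replaces $G$ by $G'=G+t^Nue_j^{\mathsf T}$ and $v$ by $v'=w\one^{\mathsf T}+t^N(f-vHu)e_j^{\mathsf T}$. We have
\[
\det(I-G')=(1-a)\det(I-G),\qquad H'=H+\frac{t^NHue_j^{\mathsf T}}{1-a},\qquad H'u=\frac{Hu}{1-a}.
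\]
Hence $(b/(1-a),G')$ is a state, and the new point is given by its coupling $(u,v')$. By Lemma \ref{large} the two states are linked. It remains to clear column $j$.
\end{proof}

Part (b) with $b=0$ moves a diagonal entry divisible by $t^{2N}$ to any free position.

\begin{prop}\label{common}
For suitable $\rho$ and $n$ there is a diagonal state, with matrix $D$, which has the following properties.
\begin{enumerate}[(1)]
\item For $i=1,2$ there is an approximant $\bM_i=U_i(I-G_i)V_i$ of $D$, with $U_i,V_i\in\Gamma$ giving a positive equivalence, whose type is constantly $X_{G_i}$.
\item For each $m>N$ the state is linked to a diagonal state with a free index in which $G$ has an entry $t^m$.
\end{enumerate}
\end{prop}

\begin{proof}
We treat $G_1$ and $G_2$ in parallel. All moves below have parameters divisible by $t^N$.

\emph{Step 1: preparation.} Make the vertices lying on no cycle isolated. Since $r\ge2$, there are infinitely many first return paths to vertex $1$, and their lengths have greatest common divisor one. Repeat left moves on a shortest edge from $1$ to another vertex. After a while vertex $1$ carries a loop $e$ of length at least $2N$, and also at least two other loops whose lengths have greatest common divisor one. Again isolate the vertices lying on no cycle. Then subdivide $e$ by a new vertex $0$ into two edges of length at least $N$.

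Apart from isolated vertices, the matrix is now $\mat{0}{v_0}{u_0}{G^\circ}$, where $G^\circ$ is primitive. The coefficients of the entries of $H^\circ=(I-G^\circ)^{-1}$ are asymptotic to positive multiples of $\beta_i^k$, where $1<\beta_i<\lambda$. Put $\beta_0=\max(\beta_1,\beta_2)$ and fix $\beta\in(\beta_0,\lambda)$. We require $\rho<1/\beta$. Then $f=v_0H^\circ u_0$ and $G^\circ\oplus0$ form a state, for any number of free indices.

\emph{Step 2: passing to a point.} For large $K$, the row $(v_0-w\one^{\mathsf T})H^\circ$ and the column $H^\circ(u_0-w\one)$ are nonnegative. The row operation on row $0$ and the column operation on column $0$ with these parameters replace $v_0,u_0$ by $w\one^{\mathsf T},w\one$. They replace the corner entry by $f-w^2\one^{\mathsf T}H^\circ\one$. By Lemma \ref{greedy}, their truncations to degrees less than $k$ are sequences of moves on graph matrices.

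Let $w_k$ be the part of $w$ of degree less than $k/2$. For each free index $j$, replace loops $w_k^2$ at the vertex $0$ by edges $w_k$ from $0$ to $j$ and edges $w_k$ from $j$ to $0$. The corner entry contains enough loops when $K$ is large. This is the inverse of a sequence of moves, and the moves amount to two elementary operations with parameter $w_k$.

As $k\to\infty$, the resulting graph matrices converge to the point given by the coupling $(w\one,w\one^{\mathsf T})$ of $(f,G^\circ\oplus0)$. They all present $X_{G_i}$, and they are obtained by one word of fixed length over $J_N$. So (1) holds for these two initial states. It remains to link both of them to one state satisfying (2).

\emph{Step 3: splitting off the short orbits.} Clear all columns. The diagonal entries $g$ obtained are congruent modulo $t^{2N}$ to the entries in hypothesis (a), and the coefficients of $(1-g)^{-1}$ are $O(\beta_0^k)$. By Lemma \ref{link}(b) we separate each $t^{m_i}$ from the rest of its entry. These monomials keep their positions from now on.

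Fix a large $L\geq2N$. Take the core or one of the remaining entries, call it $h$, and suppose that its lowest monomial $t^m$ has $m<L$. By Lemma \ref{link}(c) or (b) we replace $h$ by $(h-t^m)/(1-t^m)$ and a new entry $t^m$, which is set aside. After finitely many steps, the core $f'$ and the remaining entries, which we call \emph{leftovers}, are divisible by $t^L$.

Let $q_m$ be the number of periodic orbits of length $m$, so that $\delta=\prod_m(1-t^m)^{q_m}$. Comparing determinants shows that on each side exactly $q_m$ entries $t^m$ have been set aside for every $m<L$. It also shows that, for $L\le k<2L$, the coefficients of $t^k$ in $f'$ and in the leftovers of that side add up to $q_k$.

\emph{Step 4: equalizing the leftovers.} Each leftover $g'$ comes from an entry $g$ with $(1-g')^{-1}\le(1-g)^{-1}$, and the number of leftovers is bounded independently of $L$. So the sum $g^*$ of all leftovers of both sides has coefficients $O(\beta_0^k)$, uniformly in $L$. Put $p=\lceil\beta^L\rceil$. Since $q_k\sim\lambda^k/k$, we can choose $L$ such that
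\[
p\rho^L<1,\qquad g^*_k\le\beta^k\quad(k\ge L),\qquad f'_k\ge3\beta^k+p\quad(L\le k<2L).
\]
On both sides, split off $a=pt^L$ from the core by Lemma \ref{link}(c). The new core $f''=(f'-a)/(1-a)$ satisfies $f''_k\ge3\beta^k$ and $f''_k\ge p^{k/L-2}$ for all $k\ge L$. Hence $f''-g^*\ge f''/2$. This series dominates $(1-g)^{-1}$ for every non-core entry $g$ on either side.

So by Lemma \ref{link}(c) we can split off from the core, one at a time, a copy of each leftover of the other side. The core stays above $f''-g^*$ throughout. Now both sides have the same non-core entries, and we move them to the same positions. The cores then agree as well, because the determinants do.

The number of free indices used in Steps 3 and 4 depends only on the series involved. We take $n$ so large that two free indices are left. For $N<m<L$, property (2) holds because $q_m\ge1$ by hypothesis (b). For $m\ge L$ the core contains $t^m$, which we can split off.
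\end{proof}

\section{Proof of the main theorem}\label{proof}

We fix $\rho$, $n$ and $D=\diag(d_0,\dots,d_{n-1})$ as in Proposition \ref{common}. We also fix a coupling of this state, and let $A$ be the corresponding point. The entries $d_j$ with $j\ne0$ are units of $\cA$, and $d_0\cA=\delta\cA$.

\begin{lemm}\label{short}
Every $g\in\SL_n(\cA)$ near $I$ is a product of a bounded number of elementary matrices, whose parameters tend to zero as $g\to I$.
\end{lemm}

\begin{proof}
Gaussian elimination reduces $g$ to a product of $n-1$ matrices of the form $\diag(d^{-1},d)$, with $d$ near $1$. Write $1-d=xy$ with $x,y$ small. Then each of these matrices is some $W_{ij}(x,y)$.
\end{proof}

\begin{prop}\label{central}
If $g\in\Gamma$ and $\bar g=I$, then $[g\bM]=[\bM]=[\bM g]$ for every approximant $\bM$ of $D$.
\end{prop}

\begin{proof}
Call $g\in E_n(\cR)$ \emph{harmless} if $\bar g=I$ and left multiplication by $g$ preserves the types of all approximants of $D$. The harmless elements form a group containing $E_n(\cR,\cN)$. By (E2), every element of $E_n(\cR)$ with limit $I$ is central modulo $E_n(\cR,\cN)$. Hence conjugates of harmless elements are harmless. For the same reason, harmlessness may be tested at the point $A$, or at any state linked to ours.

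\emph{Step 1: for $m>N$, the word $c_m$ is harmless for a suitable pair of indices.} Pass to a state with an entry $t^m$ at $i$ and a free index $j$. Let $t^m=xy$, where $x$ and $y$ are positive powers of $t$, and put $d=1-t^m$. Replacing the block with indices $i,j$ by $\mat0xy0$ gives a state. Clearing its columns in the two possible orders, we get
\begin{align*}
E_{ji}(y/d)E_{ij}(x)\mat{1}{-x}{-y}{1}&=\diag(d,1),\\
E_{ij}(x/d)E_{ji}(y)\mat{1}{-x}{-y}{1}&=\diag(1,d).
\end{align*}
By Lemma \ref{link}(a), the word $W_{ij}(x,y)$ carries approximants of the first diagonal state to approximants of the second and preserves types. Taking $x=t$ and $x=t^2$, we see that $c_m$ is harmless.

\emph{Step 2: reduction to small parameters.} Let $N'>N$ be large, depending only on $n$, $\rho$ and $A$. Represent $g$ by a word which is trivial in $\St_n(\Z[t]/t^N)$. Its image in $\St_n(\Z[t]/t^{2N'})$ lies in the kernel described in (E4). Multiplying $g$ by harmless elements $c_m^{\pm1}$, we may assume that this image is trivial. Since $J_{2N'}\subset J_{N'}^2$, fact (E1) then gives $g\in E_n(J_{N'})$.

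Split each parameter into finitely many monomials and a small tail. We get $g=g_p\cdots g_1$, where each $g_a$ is elementary and the limit of its parameter lies in $t^{N'}\cA$ and has norm at most $\rho^{N'}$. Let $h_a(t)$ be the limit of $g_a\cdots g_1$. Thus $h_0=h_p=I$.

\emph{Step 3: contracting the loop.} Let $\cA_\R$ be defined like $\cA$, but with real coefficients. Call two invertible matrices $h,h'$ over $\cA_\R$ \emph{close} if $\|h'h^{-1}-I\|=O(\rho^{N'})$, with a constant depending only on $n$ and $\rho$.

Every $h\in\SL_n(\cA_\R)$ congruent to $I$ modulo $t^{N'}$ is close to an element of $\SL_n(\cA)$. Indeed, we can choose the coefficients of a matrix $\eta\equiv0\pmod{t^{N'}}$ successively, all in $[-\frac12,\frac12]$, so that $(I+\eta)h$ has integer coefficients. Its determinant $\det(I+\eta)$ is a unit of $\cA$ near $1$, and we divide the first row by it.

Choose $0=\tau_0<\dots<\tau_q=1$ so densely that $h_a(\tau_bt)$ and $h_a(\tau_{b+1}t)$ are close for all $a,b$. The matrices $h_a(\tau_bt)$ and $h_{a+1}(\tau_bt)$ are also close. Replace each $h_a(\tau_bt)$ by a close matrix $h_{a,b}\in\SL_n(\cA)$, keeping those on the boundary of the grid. These equal $h_a$ on the side $b=q$, and $I$ on the other three sides.

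To each edge of the grid we assign a word over $\cR$ whose limit is the quotient of the matrices at its ends. On the side $b=q$ we use the $g_a$, on the other three sides the empty word, and elsewhere Lemma \ref{short}. The word around each square has limit $I$. Its length is bounded in terms of $n$, and the limits of its parameters are as small as we wish when $N'$ is large. By Lemma \ref{small}, applied at $A$, this word is harmless. The word around the whole grid is $g$, and it is a product of conjugates of the words around the squares. So $g$ is harmless.

Lemmas \ref{small} and \ref{link}(a) hold on both sides. So the same argument, with all words transposed, applies to right multiplication.
\end{proof}

We need three remarks on the evaluation map $a\mapsto a(1/\lambda)$ from $\cA$ to $\R$. Expansions in base $\lambda$ show that it maps $t^N\cA$ onto $\R$, and that small numbers are values of elements of small norm. Its kernel is $\delta\cA$. Indeed, if $a(1/\lambda)=0$, then $a/(1-\lambda t)\in\cA_\R$ because $\lambda\rho>1$. The polynomial $\delta/(1-\lambda t)$ has no zeros in the disc, so it is a unit of $\cA_\R$. Finally, $a/\delta$ has integer coefficients because $\delta(0)=1$. It follows that
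\begin{equation}\label{crt}
\cA/t^N\delta\cA=\Z[t]/t^N\times\R .
\end{equation}

\begin{lemm}\label{stab}
Let $\bM$ be an approximant of $D$. Let $U\in\Gamma$, and suppose that row $0$ of $\bar U(1/\lambda)$ is $e_0^{\mathsf T}$. Then there are $U',V'\in\Gamma$ with $U'\bM V'=\bM$ and $\bar U'=\bar U$.
\end{lemm}

\begin{proof}
The pairs $U',V'\in E_n(\cR)$ with $U'\bM V'=\bM$ form a group, and those lying in $\Gamma$ form a normal subgroup. Let $\Lambda$ and $\Lambda_N$ be the corresponding groups of limits $\bar U'$. Then $\Lambda_N$ is normal in $\Lambda$, and we must show that $\bar U\in\Lambda_N$.

Let $i\ne j$ and $s\in\cR$. Put $a=s(\bM_{jj}e_i-\bM_{ji}e_j)$ and $b=e_j^{\mathsf T}\bM$, so that $ba=0$. Then
\[
(I+\bM ae_j^{\mathsf T})\,\bM\,(I-ab)=\bM .
\]
The first factor is a product of elementary matrices, with limit $E_{ij}(\bar sd_id_j)$. The last factor is also such a product. To see this, pick $l\ne i,j$ and put $b'=b-b_le_l^{\mathsf T}$; then
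\[
I-ab=[I-ae_l^{\mathsf T},\,I+e_lb']\,(I-b_lae_l^{\mathsf T}).
\]
Both factors lie in $\Gamma$ if $s\in J_N$.

Symmetrically, let $b=s(\bM_{ii}e_j^{\mathsf T}-\bM_{ji}e_i^{\mathsf T})$. Then $(I+\bM e_ib)\,\bM\,(I-e_ib\bM)=\bM$, and the first factor has limit $E_{ij}(\bar sd_i^2)$. We conclude that $\Lambda$ contains $E_{ij}(y)$ whenever $i\ne0$ or $y\in\delta\cA$. The group $\Lambda_N$ contains those of them with $y\in t^N\cA$.

Next, $E_n(\cA,t^N\delta\cA)\subset\Lambda_N$. By (E1) it suffices to consider $E_{ji}(c)E_{ij}(y)E_{ji}(-c)$ with $y\in t^N\delta\cA$. For $j\ne0$ the claim follows from normality. For $j=0$ pick $l\ne0,i$ and write $E_{i0}(y)=[E_{il}(y),E_{l0}(1)]$. Conjugation by $E_{0i}(c)$ turns this into the commutator of $E_{0l}(cy)E_{il}(y)\in\Lambda_N$ and $E_{l0}(1)E_{li}(-c)\in\Lambda$.

Finally, represent $\bar U$ by a word over $\cA$ which is trivial in $\St_n(\Z[t]/t^N)$. The real matrix $\bar U(1/\lambda)$ is a product of matrices $E_{ij}$ with $i\ne0$. By (E3), the image of our word in $\St_n(\R)$ is also a word in such generators. Lift the parameters of the latter to $t^N\cA$, and divide $\bar U$ by the resulting element of $\Lambda_N$. We get a word which is trivial over both factors in \eqref{crt}. By (E3), its matrix lies in $E_n(\cA,t^N\delta\cA)\subset\Lambda_N$.
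\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Let $\bM_1,\bM_2$ be given by Proposition \ref{common}. By hypothesis (c), we have $\bM_2=U\bM_1V$ with new $U,V\in\Gamma$, and this equivalence is positive. So row $0$ of $\bar U(1/\lambda)$ is $ce_0^{\mathsf T}$ with $c>0$.

We first reduce to $c=1$. Let $x\in\cA$ be near $1$, and put $h=\diag(x,x^{-1},1,\dots,1)$. By Lemma \ref{short}, the matrices $\Phi h\Phi^{-1}$ and $\Psi^{-1}h^{-1}\Psi$ are limits of short words $g,g'$ with small parameters. In particular $g,g'\in\Gamma$. Put
\[
\bM_1'=(\Phi^{-1}g\Phi)\,\bM_1\,(\Psi g'\Psi^{-1}).
\]
This is an approximant of $hDh^{-1}=D$. By Lemma \ref{small}, applied at $A$, it has the same type as $\bM_1$. Replacing $\bM_1$ by $\bM_1'$ divides $c$ by $x(1/\lambda)$, which can be any number near $1$. After finitely many such steps we have $c=1$.

Now Lemma \ref{stab} gives $U',V'\in\Gamma$ such that
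\[
\bM_2=(UU'^{-1})\,\bM_1\,(V'^{-1}V)
\]
and the first factor has limit $I$. Since $\det D\ne0$, the last factor also has limit $I$. By Proposition \ref{central}, $[\bM_2]=[\bM_1]$. These types are the constant sequences $X_{G_2}$ and $X_{G_1}$, so the two SFTs are conjugate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (i)$\Rightarrow$(ii)$\Rightarrow$(iii) and (i)$\Rightarrow$(iv)$\Rightarrow$(v). By Lemma \ref{match}, it remains to show that matched irreducible SFTs are flip conjugate.

They have the same numbers of periodic orbits of each length, and so the same entropy and the same period $p$. If the entropy is zero, each is a single orbit of length $p$. Otherwise $X$ and $Y$ are towers of height $p$ over mixing SFTs $X'$ and $Y'$ of positive entropy. These are again matched, as one sees by extending functions by zero and by summing functions along the towers. By Proposition \ref{generic} and Theorem \ref{crit}, $X'$ and $Y'$ are flip conjugate. Hence so are $X$ and $Y$.
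\end{proof}

\section{Examples and Bratteli-Vershik models}

\begin{example}
A full shift is conjugate to its inverse. So an irreducible SFT which is orbit equivalent to the full shift on $k$ symbols, or has the same crossed product, is conjugate to that full shift.
\end{example}

\begin{example}
The inverse cannot be omitted from Theorem \ref{main}. The matrix $\mat{19}{5}{4}{1}$ is not shift equivalent to its transpose \cite[\S7.4]{LM}. So its edge shift is not conjugate to its inverse, although the two have the same orbits.
\end{example}

We end by returning to Bratteli diagrams. Call a Bratteli-Vershik model \emph{basic} if no orbit contains two maximal paths. This is the condition that the maximal paths form a basic set; see \cite{Sh} for the construction of such sets. For minimal systems, changing the order on a diagram can change the entropy. For SFTs we get the opposite.

\begin{cor}
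Suppose that two orders on the same Bratteli diagram give basic models of irreducible shifts of finite type. Then these shifts are flip conjugate.
\end{cor}

\begin{proof}
In a basic model, a periodic orbit contains exactly one maximal path, so it is a finite class of cofinal paths. Conversely, take a finite class of cofinal paths. The preimage of its minimal path is a maximal path in the same orbit, and hence it is the maximal path of this class. So the class is a periodic orbit. Thus the periodic orbits are exactly the finite cofinality classes, which do not depend on the order. The identity map of the path space therefore satisfies condition (iii) of Theorem \ref{main}.
\end{proof}

\end{document}
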